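# Polyhedral Approximation of Riemannian Manifolds with One-Sided Curvature Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A manifold glued from simplices of constant curvature $\kappa$ has curvature at least $\kappa$ exactly when none of its angle defects is negative. Petrunin found a pointwise condition on the curvature tensor that every smooth Lipschitz limit of such polyhedra must satisfy, and he conjectured that it is also sufficient. We prove this conjecture, with no assumption on the tangent bundle and without compactness. The proof writes each angle defect as the integral of its linearization and chooses the edge lengths so that the linearization is a positive combination of areas of convex polygons. With the opposite sign, the construction yields approximations by locally $\mathrm{CAT}(\kappa)$ polyhedra. On closed manifolds both approximations are second-order accurate.

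## 1. Introduction

A Riemannian manifold can be approximated by a polyhedron by triangulating it and giving each edge its geodesic length. The resulting angle defects reproduce the scalar curvature on average [6], but individual defects can have either sign. This matters in comparison geometry, where one defect of the wrong sign destroys a curvature bound. It is therefore natural to ask which Riemannian manifolds are limits of polyhedra of curvature at least $\kappa$.

Petrunin [12] identified the obstruction. Say that $\operatorname{cosec}\ge\kappa$ if the curvature tensor exceeds the tensor of constant curvature $\kappa$ by a sum of squares of decomposable 2-forms. He showed that this condition is necessary for Lipschitz approximation by polyhedra of the same dimension and curvature at least $\kappa$. Allowing an arbitrarily small loss in $\kappa$, he proved that it is sufficient locally, and that it is sufficient globally if $\kappa>0$ or if the tangent bundle is stably trivial. He conjectured that it is always sufficient.

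We prove that conjecture here (Theorem 4.1 and Corollary 4.2). No loss in $\kappa$ is needed if $\kappa\neq0$ or if the inequality is strict. We also prove the corresponding statement for upper curvature bounds.

Our starting point is an idea of Gawlik [8], who expressed the angle defect as the integral of its linearization along a path of Regge metrics. In two dimensions he identified the linearization with a discretization of $\frac12\operatorname{div}\operatorname{div}(\sigma-\delta\operatorname{Tr}\sigma)$. For $\sigma=df\otimes df$, this expression equals $\det\operatorname{Hess}f$. Its discrete counterpart, in any dimension, is the area of a convex polygon whenever $f$ is convex and piecewise affine. We correct the squared geodesic lengths by an explicit fourth-order term so that, in every normal chart, the perturbation of the model metric is a positive combination of such tensors, up to a displacement of the vertices. The functions $f$ depend on the chart, but the edge lengths do not. This is why no topological obstruction appears.

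The complex projective plane shows what is gained. Its Fubini–Study metric has $\operatorname{cosec}\ge0$, but it is simply connected and its tangent bundle is not stably trivial, so the global results of [12] do not apply. We find that it is a Lipschitz limit of polyhedra of curvature at least $\kappa$, for every $\kappa<0$.

Several ingredients come from earlier work. The decomposition of the curvature into Gauss-equation terms of positive definite forms is Petrunin's. He realizes these forms as second fundamental forms of an embedding with a framed normal bundle, which is the source of his hypothesis on the tangent bundle. We use no embedding. Our coarse mesh is a generic Delaunay triangulation in the spirit of Boissonnat, Dyer, and Ghosh [2], and we refine it using a rank-one decomposition of the kind introduced by Nash [11]. The convergence theorems in [6, 8, 9] concern discrete curvature in integrated form and do not control the sign of each defect. For upper bounds, the closest result we know is that of Charney, Davis, and Moussong [5], who constructed nonpositively curved piecewise Euclidean metrics on manifolds of constant negative curvature.

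Section 2 decomposes the smooth curvature tensor. Section 3 linearizes the angle defect and defines the polyhedral metric. Section 4 states and proves the curvature bounds, and Section 5 gives examples.

## 2. The Smooth Curvature Tensor

### 2.1. Preliminaries

Let $(M,g)$ be a smooth connected Riemannian manifold without boundary, of dimension $n\ge2$. We write $d$ for its distance and $\delta$ for the Euclidean metric. The curvature tensor $R$ is normalized so that $R(X,Y,X,Y)$ is the sectional curvature when $X,Y$ are orthonormal. For a covector $\alpha$ put $\alpha^2=\alpha\otimes\alpha$, and for a symmetric bilinear form $s$ put
$$s^{(2)}(X,Y,Z,W)=s(X,Z)s(Y,W)-s(X,W)s(Y,Z).$$

Let $\mathcal C_x$ be the convex cone generated by the tensors
$$(\alpha\wedge\beta)\otimes(\alpha\wedge\beta)=(\alpha^2+\beta^2)^{(2)},\qquad \alpha,\beta\in T_x^*M,\tag{2.1}$$
inside the space of algebraic curvature tensors at $x$. We write $\operatorname{cosec}\ge\kappa$ if $R-\kappa g^{(2)}\in\mathcal C_x$ for all $x$, and $\operatorname{cosec}>\kappa$ if this tensor always lies in the interior of $\mathcal C_x$. The conditions $\operatorname{cosec}\le\kappa$ and $\operatorname{cosec}<\kappa$ are defined in the same way using $\kappa g^{(2)}-R$.

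The tensors (2.1) span the space of algebraic curvature tensors, because sectional curvatures determine the curvature tensor. Their average over orthonormal pairs is a positive multiple of $g^{(2)}$. Hence every nonzero linear functional that is nonnegative on $\mathcal C_x$ is positive on $g^{(2)}$, so $g^{(2)}$ is an interior point. In particular, $\operatorname{cosec}\ge\kappa$ implies $\operatorname{cosec}>\kappa'$ for all $\kappa'<\kappa$.

### 2.2. Decomposition of the Curvature

Until the end of the proof of Theorem 4.1, we assume either $\operatorname{cosec}>\kappa$, in which case we set $\iota=1$, or $\operatorname{cosec}<\kappa$, in which case we set $\iota=-1$.

**Lemma 2.1.** *There are smooth metrics $s_j\ge g$ on $M$ and smooth functions $w_j\ge0$, with compact and locally finite supports, such that $\sum_jw_j>0$ and*
$$R-\kappa g^{(2)}=\iota\sum_j w_j\,s_j^{(2)}.\tag{2.2}$$

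*Proof.* Let $T=\iota(R-\kappa g^{(2)})$, and let $\mathcal D_x$ be the convex cone generated by the tensors $s^{(2)}$ with $s$ positive definite. By (2.1), the closure of $\mathcal D_x$ contains $\mathcal C_x$, so $T(x)$ is an interior point of $\mathcal D_x$. Choose a basis consisting of generators of $\mathcal D_x$. Subtracting a small multiple of their sum from $T(x)$ leaves an element of $\mathcal D_x$. Thus $T(x)$ is a finite combination, with positive coefficients, of tensors $s_i^{(2)}$ that include a basis.

Rescale the $s_i$ and extend them to metrics $s_i\ge g$ on $M$. Near $x$, solve for the coefficients of the basis elements while keeping the other coefficients fixed. This represents $T$ near $x$ with smooth positive coefficients. A partition of unity gives (2.2). ∎

The correction to the edge lengths comes from the following identity. Put
$$\mu(b,b',e)=(b-b')^2-(b+b')e-\tfrac1{12}e^2 .$$

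**Lemma 2.2.** *Let $s$ be a symmetric form on $\mathbb R^n$ with matrix $S$. Given $y\in\mathbb R^n$ and $b\in\mathbb R$, set*
$$f=\tfrac12s(y,y)+b,\qquad X=\big(b+\tfrac16s(y,y)\big)Sy,$$
*and define $f',X'$ from $y',b'$ in the same way. Then*
$$-\tfrac13s^{(2)}(y,y',y,y')+\mu\big(b,b',s(y-y',y-y')\big)=(f-f')^2-2\langle y-y',X-X'\rangle .$$

*Proof.* With $A=s(y,y)$, $B=s(y',y')$, and $D=s(y,y')$, both sides expand to
$$(b-b')^2-(b+b')(A+B-2D)-\tfrac1{12}(A^2+6AB+B^2)+\tfrac13(A+B)D.\qquad∎$$

## 3. Discretization

### 3.1. Linearization of the Angle Defect

Let $u=(u_{pq})$ be the squared edge lengths of a nondegenerate Euclidean simplex, and let $k$ be small. Parametrize the simplex of curvature $k$ with these edge lengths by barycentric coordinates $t$, using central projection in the quadric model. Its metric is
$$G(u,k)(\dot t,\dot t)=\frac{Q(\dot t,\dot t)}{1+kQ(t,t)}-\frac{k\,Q(t,\dot t)^2}{(1+kQ(t,t))^2},\qquad Q(t,t')=-\sum_{p,q}\frac{1-\cos\sqrt{k u_{pq}}}{k}\,t_pt'_q .\tag{3.1}$$
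This is smooth in $(u,k)$, including at $k=0$. There it is the constant form whose value on the edge $pq$ is $u_{pq}$.

A *$\kappa$-polyhedral metric* on a triangulated manifold is obtained by gluing simplices of curvature $\kappa$. We call simplices of dimension $n-1$ *facets* and those of dimension $n-2$ *hinges*. The *angle defect* $\Theta_F$ of a hinge $F$ is $2\pi$ minus the total dihedral angle at $F$. We use two standard criteria, in which curvature bounds are meant locally and in the sense of Alexandrov.

- **(A)** A $\kappa$-polyhedral metric has curvature $\ge\kappa$ if and only if $\Theta_F\ge0$ for every hinge [4], [1, Chapter 12].
- **(B)** It has curvature $\le\kappa$ if no link of a simplex contains an isometrically embedded circle of length less than $2\pi$. This follows from [3, Theorems II.5.2 and II.5.4] by induction on the dimension of the link.

Regard $\Theta_F$ as a function of $k$ and of the squared lengths in the star of $F$. If $\Theta_F(u^0,k)=0$ and $u$ is near $u^0$, then, as in [8],
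$$\Theta_F(u,k)=\int_0^1D_u\Theta_F\big((1-t)u^0+tu,\,k\big)\cdot(u-u^0)\,dt.\tag{3.2}$$

On a triangulation in $\mathbb R^n$, a variation of $u$ is the same as a *Regge tensor* $\sigma$, that is, a piecewise constant symmetric form whose restrictions to common faces agree. Let $L_F(\sigma)$ be the derivative at $t=0$ of the defect of $\delta+t\sigma$. The *jump* of a continuous, piecewise smooth function $f$ across the facet $K\cap K'$ is $\langle\nabla f|_{K'}-\nabla f|_K,\mathbf n\rangle$, where the unit normal $\mathbf n$ points into $K'$.

**Lemma 3.1.** *Let $X$ be a vector field and $f$ a function, both continuous and piecewise affine. Then $L_F(\operatorname{sym}DX)=0$. If $f$ has nonnegative jumps across the facets containing $F$, then $L_F(df^2)$ is the area of the convex hull of the projections to $F^\perp$ of the gradients $\nabla f|_K$, $K\supset F$.*

*Proof.* Let $J$ be the rotation of the plane $F^\perp$ by $\pi/2$. The simplices around $F$ project to sectors, which we number counterclockwise. Let the unit vector $\tau_i$ span the ray between sectors $i-1$ and $i$.

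Dihedral angles are measured in the quotient metric modulo the directions of $F$, and the first variation of this metric is $\sigma|_{F^\perp}$. In that plane, the map $I+t\sigma/2$ turns a unit vector $\tau$ at the rate $\frac12\sigma(\tau,J\tau)$. Summing over the sectors gives Christiansen's formula [7],
$$L_F(\sigma)=\tfrac12\sum_i(\sigma_i-\sigma_{i-1})(\tau_i,J\tau_i).$$

For $\sigma=2\operatorname{sym}DX$, the $i$th summand is the difference between the values of $\langle DX\,J\tau,\tau\rangle-\langle DX\,\tau,J\tau\rangle$ on the two sectors, since $DX\,\tau_i$ is the same on both. This quantity does not depend on the unit vector $\tau\in F^\perp$, so the sum telescopes to zero.

For $\sigma=df^2$, let $a_i$ be the projected gradients. Then $a_i-a_{i-1}=c_iJ\tau_i$, where $c_i\ge0$ is the jump. The $i$th summand is $c_i\langle a_i,\tau_i\rangle=\det(a_{i-1},a_i)$. Hence $L_F(df^2)$ is the signed area of the closed polygon with vertices $a_i$. Its side directions $J\tau_i$ turn once counterclockwise, so it is convex and positively oriented. ∎

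The same proof applies to any subdivision of a plane into finitely many sectors of angle less than $\pi$, with $F$ the origin.

### 3.2. Length Scales

To cover noncompact manifolds, we let the mesh size vary. For compact $M$, the functions $\rho_0,\varepsilon,\rho,h$ below can be taken constant.

Let $\gamma>0$ be a constant, to be fixed in Proposition 4.3 in terms of $n$ alone. Choose a locally finite family of relatively compact open sets $U_j\supset\operatorname{supp}w_j$. Choose a continuous function $\rho_0:M\to(0,1)$ so small that the balls $B(x,10\rho_0(x))$ have the following properties.

- Each is a convex normal ball on which $|g-\delta|\le10^{-3}$ in normal coordinates. Their union over a compact set of centers is relatively compact.
- If such a ball meets $\operatorname{supp}w_j$, then it lies in $U_j$, and the matrix of $s_j-g$ in its normal coordinates oscillates by at most $\gamma/4$.

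Given a smooth function $\varepsilon:M\to(0,10^{-2})$, choose a positive $10^{-2}$-Lipschitz function $\rho\le\rho_0$ with $\rho|\nabla\varepsilon|\le10^{-2}\varepsilon$. This is possible because any positive continuous function $\rho_1$ dominates the positive function $\inf_{x'}(\rho_1(x')+10^{-2}d(\cdot,x'))$. The mesh size is
$$h=\varepsilon\rho .$$
Since $|\nabla\log h|\le1/(50\rho)$ almost everywhere, $h/h(x)$ lies in $[\frac12,2]$ on $B(x,10\rho(x))$ and equals $1+O(\varepsilon(x))$ on $B(x,100h(x))$.

From now on, $C$ and $c$ denote positive continuous functions on $M$ that **do not depend on $\varepsilon$ or $\rho$**. The notation $O(\cdot)$ has the same meaning, and "$\varepsilon$ is small" means $\varepsilon\le c$. Constants $C_n,c_n$ depend only on $n$. In estimates near a point $x$, the functions $C,c,\varepsilon,\rho,h$ are evaluated at $x$.

The *chart at $x$* is $\hat y=h(x)^{-1}\exp_x^{-1}$, restricted to $|\hat y|\le100$ and expressed in an orthonormal frame. In this chart $h^{-2}g=\delta+O(h^2)$. The standard expansion of the distance in normal coordinates reads
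$$h^{-2}d(p,q)^2=|\hat y_p-\hat y_q|^2-\tfrac13h^2R_x(\hat y_p,\hat y_q,\hat y_p,\hat y_q)+O(h^3),\tag{3.3}$$
and it may be differentiated in $\hat y_p$ and $\hat y_q$. In particular, Euclidean distances computed in overlapping charts agree up to $O(\varepsilon)$.

### 3.3. The Triangulation

Given a triangulation, the *patch of $x$* is the union of the $n$-simplices containing $x$. A point of the patch with barycentric coordinates $t_p$ has *straight position* $y=\sum_pt_p\hat y_p$.

**Lemma 3.2.** *For small $\varepsilon$, there is a triangulation $\mathcal T$ of $M$, smooth on each simplex, such that for every $x$:*

1. *The map $y$ embeds the patch of $x$ in $\mathbb R^n$. The images of its $n$-simplices have diameter at most $3$ and volume at least $c_n$.*
2. *On each simplex of the patch, $y-\hat y=O(h^2)$ in $C^1$.*
3. *The piecewise affine interpolant of $\frac12|y|^2$ has jumps at least $c_n$ across the interior facets of the patch.*

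*Proof.* Take a maximal set of points satisfying $d(p,q)\ge\min(h(p),h(q))$ for $p\ne q$. Move the points one at a time, each by at most $1/10$ in its own chart. When moving a point, consider the previously moved points within distance $50$. Keep the new point at distance at least $a_n$ from the affine hull of any $n$ or fewer of them, and from the sphere through any $n+1$ affinely independent ones. There are at most $C_n$ such sets, and each excludes a volume at most $C_na_n$. So the choice is possible for a suitable $a_n>0$ depending only on $n$.

Now consider points in the ball $|\hat y|\le20$ of any chart. Any $n+1$ of them span a volume at least $c_n$. This follows by induction on the number of points, using the height of the point moved last and the fact that Gram determinants change by $O(\varepsilon)$ between charts. Any $n+2$ of them satisfy
$$\big|\det(1,\hat y_p,|\hat y_p|^2)_p\big|\ge c_n.\tag{3.4}$$
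Indeed, up to sign this determinant is $n!$ times the volume spanned by the first $n+1$ points, multiplied by the power of the last point with respect to their circumsphere.

Declare $n+1$ points to span a simplex of $\mathcal T$ if, in the chart at one of them, they lie on a sphere of radius at most $2$ that encloses no point of the set. The set is $1.2$-dense, so the radius is then at most $1.2$. By the volume bound and (3.4), the same simplices are obtained in any chart in which one of the points has $|\hat y|\le15$. Thus, in each chart, the straight simplices of $\mathcal T$ meeting $|\hat y|\le12$ are those of a Euclidean Delaunay triangulation, and they cover that ball. For two adjacent simplices, the vertex of one opposite their common facet has positive power with respect to the circumsphere of the other. By (3.4), this power is at least $c_n$. The jump in (3) is this power divided by twice the height of that vertex.

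Map the point of the abstract complex with barycentric coordinates $t_p$ to the center of mass [10], the minimizer of $\sum_pt_pd(\cdot,p)^2$. By (3.3) and the implicit function theorem, its chart coordinate is $\sum_pt_p\hat y_p+O(h^2)$, in $C^1$ on each simplex. On the ball of radius $12$, the map is therefore a Lipschitz-small perturbation of the identity. So it is an open embedding there, and its image contains the center $x$. Every preimage of $x$ lies in this ball. The map is consequently a homeomorphism onto $M$, and (1)–(3) follow. ∎

The triangulation $\mathcal T$ is adapted to $g$. We refine it so that it is adapted to all the $s_j$ at once.

**Lemma 3.3.** *For each $j$ there are finitely many smooth functions $\varphi_i,\lambda_i$, indexed by $i\in I_j$, and a constant $C_j$ independent of $\varepsilon$ and $\rho$, such that:*

1. *$\varphi_i$ is supported in a ball $B_i=B(x_i,3\rho(x_i))\subset U_j$. Each ball $B(x,\rho(x))$ meets $B_i$ for at most $C_n$ indices $i\in I_j$.*
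2. *$C_j^{-1}\le\lambda_i\le2$ and $|\nabla\varphi_i|+\rho|\nabla^2\varphi_i|+\rho|\nabla\lambda_i|\le C_j$.*
3. *$\big|s_j-g-\sum_{i\in I_j}\lambda_i\,d\varphi_i^2\big|\le\gamma$ on $\operatorname{supp}w_j$.*

*Proof.* Take a maximal set $\{x_a\}$ with $d(x_a,x_b)\ge\min(\rho_a,\rho_b)$ for $a\neq b$, where $\rho_a=\rho(x_a)$. The balls $B(x_a,\rho_a)$ cover $M$, and a packing argument gives the overlap bound in (1). Let $\psi_a$ be a partition of unity subordinate to the balls $B(x_a,2\rho_a)$, with $|\nabla\psi_a|\le C_n/\rho_a$. Let $\zeta_a$ be a rescaled cutoff that equals one on $B(x_a,2\rho_a)$ and is supported in $B(x_a,3\rho_a)$.

For each $a$ such that $B(x_a,2\rho_a)$ meets $\operatorname{supp}w_j$, choose linear functions $l_1,\dots,l_n$ of the normal coordinates at $x_a$ with $\sum_m dl_m^2=s_j-g$ at $x_a$. For $i=(a,m)$, set $\varphi_i=\zeta_al_m$ and $\lambda_i=\psi_a+\beta_j$, where $0<\beta_j\le1$. On $\operatorname{supp}w_j$, the sum $\sum\psi_a\,d\varphi_i^2$ is within $\gamma/2$ of $s_j-g$, by the choice of $\rho_0$. The sum $\sum d\varphi_i^2$ is bounded independently of $\rho$. A small $\beta_j$ therefore gives (3), and (2) holds by construction. ∎

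We regard the sets $I_j$ as disjoint. Let $N_j\ge1$ be constants, to be chosen below. For $i\in I_j$ put $H_i=h(x_i)/N_j$. Let $z_i$ be the function that is affine on each simplex of $\mathcal T$ and has the integer vertex values
$$z_i(p)=\lfloor\varphi_i(p)/H_i\rfloor .$$
Cut each simplex along the integer level sets of all the $z_i$ that are nonconstant on it. The cuts agree on common faces and produce a complex of convex polytopes, which we call *cells*. Let $\mathcal T'$ be its barycentric subdivision.

The rounding prevents degeneration. On a simplex of $\mathcal T$, at most $C$ of the $z_i$ are nonzero, and their vertex values are integers differing by at most $C$. Hence:

**(F)** *Over any compact subset of $M$, the subdivisions of the simplices of $\mathcal T$, written in barycentric coordinates, belong to a finite list that does not depend on $\varepsilon$ or $\rho$. In particular, in straight position the $n$-simplices of $\mathcal T'$ have volume at least $c$.*

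### 3.4. The Edge Lengths

For nearby points $p,q$, let $s_j[p,q]$ be the squared $s_j$-norm of the velocity at the midpoint of the geodesic from $p$ to $q$, parametrized by $[0,1]$. Let $w_j[p,q]$ and $\lambda_i[p,q]$ denote values at that midpoint.

Let $\chi$ be the $1$-periodic function with $\chi(z)=\frac12z(1-z)$ on $[0,1]$. It satisfies $\chi''=-1$ away from the integers, and $\chi'$ increases by $1$ at each integer. On a simplex of $\mathcal T$ put
$$\tilde b_j=\sum_{i\in I_j}\lambda_iH_i^2\chi(z_i)+\frac12\sum_{\text{edges }pq}\Big(s_j[p,q]-\sum_{i\in I_j}\lambda_i[p,q]\,H_i^2\big(z_i(p)-z_i(q)\big)^2\Big)t_pt_q.\tag{3.5}$$
This defines a continuous function on $M$.

Let $\Lambda_j\ge1$ and $\theta_j>0$ be further constants. Let $\pi_j$ be affine on each simplex of $\mathcal T'$, with value $-\Lambda_j^{\dim E}$ at the barycenter of each cell $E$. At the vertices of $\mathcal T'$, set
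$$b_j=\tilde b_j+\theta_jh^2\pi_j .$$
These values are $O(h^2)$.

**Definition 3.4.** The metric $g_h$ is the $\kappa$-polyhedral metric on $\mathcal T'$ with edge lengths given by
$$\ell_{pq}^2=d(p,q)^2+\iota\sum_jw_j[p,q]\;\mu\big(b_j(p),b_j(q),s_j[p,q]\big).\tag{3.6}$$

The correction in (3.6) is $O(h^4)$. By (F), the required simplices exist when $\varepsilon$ is small.

## 4. Curvature Bounds

We now show that $g_h$ approximates $g$ and has the required curvature.

**Theorem 4.1.** *Let $(M,g)$ be a Riemannian manifold without boundary, let $\kappa\in\mathbb R$, and let $\eta:M\to(0,1)$ be continuous. If $\operatorname{cosec}>\kappa$, then there is a $\kappa$-polyhedral metric $g_h$ of curvature $\ge\kappa$, on a locally finite triangulation of $M$, such that*
$$(1-\eta)g\le g_h\le(1+\eta)g$$
*on every simplex. If $\operatorname{cosec}<\kappa$, the same holds with curvature $\le\kappa$.*

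*If $M$ is compact, then in either case such a metric exists for every small constant $h$, with $\eta=Ch^2$. Its triangulation consists of $O(h^{-n})$ uniformly shape-regular simplices of diameter comparable to $h$, and $ch^2\le|\Theta_F|\le Ch^2$ at every hinge.*

Recall that $M$ is a *Lipschitz limit* of a sequence of spaces if there are homeomorphisms from them to $M$ whose bi-Lipschitz constants tend to $1$. The first assertion of the next corollary is Petrunin's conjecture.

**Corollary 4.2.** *Let $M$ be complete, with $\operatorname{cosec}\ge\kappa$. For every $\kappa'<\kappa$, $M$ is a Lipschitz limit of complete $\kappa'$-polyhedral manifolds of curvature $\ge\kappa'$. If $\kappa\ne0$, one may take $\kappa'=\kappa$. The same statements hold with all inequalities reversed.*

*Proof.* Apply Theorem 4.1 with $\kappa'$ and with constants $\eta\to0$. If $\kappa\neq0$, apply it with $\kappa$ to the metrics $ag$, where $a\to1$ from the side on which $\kappa/a>\kappa$. Upper bounds are treated in the same way. ∎

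Together with the necessity theorem of [12], this characterizes the smooth Lipschitz limits of polyhedra of curvature $\ge\kappa$ for every $\kappa\neq0$. When $\kappa=0$ and $R$ touches the boundary of $\mathcal C_x$, we do not decide whether $\kappa'=0$ is possible.

The proof of Theorem 4.1 has three steps. Proposition 4.3 shows that the weights $b_j$ define strictly convex piecewise affine functions in every chart. Proposition 4.4 deduces the sign of the defects from (3.2). Lemma 4.5 provides the link condition needed for upper bounds.

### 4.1. Convexity

**Proposition 4.3.** *The constants $\gamma,N_j,\Lambda_j,\theta_j$ can be chosen independently of $\varepsilon$ and $\rho$ so that the following holds for small $\varepsilon$. For each $x\in\operatorname{supp}w_j$, there is a continuous function $f_j$ on the straightened patch of $x$, affine on each simplex of $\mathcal T'$, with $|f_j|\le C$ and with jumps at least $c$ across all interior facets, such that*
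$$h^{-2}b_j(p)=f_j(y_p)-\tfrac12s_j(x)(y_p,y_p)+O(\varepsilon)\tag{4.1}$$
*at every vertex $p$ of $\mathcal T'$ in the patch.*

*Proof.* Write $s=s_j(x)$, and freeze each $\lambda_i$ at its value at $x$. Only the indices $i\in I_j$ for which $B_i$ meets $B(x,\rho(x))$ contribute. For these, $\nu_i=H_i/h(x)$ lies between $1/(2N_j)$ and $2/N_j$. On each simplex $K$ of $\mathcal T$ in the patch, define in the coordinates $y$
$$r_K=s-\sum_i\lambda_i\nu_i^2\,dz_i^2,$$
$$\tilde f=\tfrac12s(y,y)+\sum_i\lambda_i\nu_i^2\chi(z_i)+\tfrac12\sum_{\text{edges }pq}r_K(y_p-y_q,y_p-y_q)\,t_pt_q .\tag{4.2}$$
The edge values of $r_K$ do not depend on $K$, so $\tilde f$ is continuous. The last sum has Hessian $-r_K$, as one checks on the edge vectors of $K$. The Hessians of the three terms therefore cancel, and $\tilde f$ is affine on each cell.

Set $f_j=\tilde f+\theta_j\pi_j$. Across the patch, the unfrozen $\lambda_i$ and the ratio $h/h(x)$ vary by $O(\varepsilon)$. Also,
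$$h^{-2}s_j[p,q]=s(y_p-y_q,y_p-y_q)+O(h).$$
Since $h\le\varepsilon$, comparing (3.5) with (4.2) gives (4.1). It remains to bound the jumps. There are three kinds of facets.

*Facets contained in a facet of $\mathcal T$.* In this paragraph $C_j$ may increase from line to line, but it does not depend on $N_j$. Taylor expansion of $\varphi_i$ and Lemma 3.2(1) give
$$|\nu_i\nabla z_i-\nabla\varphi_i(x)|\le C_j(N_j^{-1}+\varepsilon).$$
By Lemma 3.3(3), it follows that $|r_K-\delta|\le\gamma+C_j(N_j^{-1}+\varepsilon)$.

The first term of (4.2) is smooth, and the second has gradient at most $C_j/N_j$. If $r_K$ is replaced by $\delta$, the third term becomes the interpolant of $\frac12|y|^2$ minus $\frac12|y|^2$. By Lemma 3.2(3), the jump of $\tilde f$ is therefore at least
$$c_n-C_n\gamma-C_j(N_j^{-1}+\varepsilon).$$
Fix $\gamma$ with $C_n\gamma\le c_n/4$. Then fix each $N_j$ with $C_j/N_j\le c_n/4$. For small $\varepsilon$, the jump is at least $c_n/4$. These choices fix the lists in (F).

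*Facets inside $K$ that lie on a cut.* The jump of $\tilde f$ is $\sum\lambda_i\nu_i^2|\nabla z_i|$, summed over those $i\in I_j$ that produce this cut. It is nonnegative. If the cut is produced by some $i\in I_j$, the jump is at least $c$, because a nonconstant affine function with integer vertex values has gradient at least $1/3$.

A cut may, however, be produced only by indices from other families $I_{j'}$. To obtain a positive jump there as well, we enlarge the sums in (3.5) and (4.2). Let them also run over the indices $i\in I_{j'}$ of the finitely many families $j'\neq j$ with $U_{j'}\cap U_j\neq\emptyset$. Each added index keeps its own $H_i$ and $z_i$, and its coefficient $\lambda_i$ in $b_j$ is a small constant $\lambda^{(j)}>0$. From now on, $b_j$ and Definition 3.4 are understood with these terms included.

The added terms do not change $\mathcal T'$. The function $\tilde f$ is still affine on each cell, and the bound $b_j=O(h^2)$ and (4.1) still hold. The jumps of the first kind change by $O(\lambda^{(j)})$, so they remain at least $c_n/8$ if $\lambda^{(j)}$ is small enough, independently of $\varepsilon$ and $\rho$. The patch lies in $U_j$, so every cut in it is now produced by an index in the sum. All jumps of the second kind are therefore at least $c$.

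*Facets inside an $n$-dimensional cell.* Here $\tilde f$ has no jump. Such a facet corresponds to a flag of cells $(E_l)$ from which one dimension $m<n$ is missing. The flag has two completions, by cells $E$ and $E'$ of dimension $m$. Denote barycenters by $o(\cdot)$. There is an affine relation
$$o(E_{m+1})=a\,o(E)+a'o(E')+\sum_{l<m}a_l\,o(E_l),\qquad a,a'>0.$$
For $m=0$ this is the midpoint formula. For $m>0$ it holds because, modulo the affine hull of $E_{m-1}$, the point $o(E_{m+1})$ lies inside the sector spanned by $o(E)$ and $o(E')$.

The jump of $\pi_j$ across the facet is a positive multiple of
$$\Lambda_j^{m+1}-(a+a')\Lambda_j^m-\sum_{l<m}a_l\Lambda_j^l .$$
By (F), a single large $\Lambda_j$ makes all these jumps at least $c$, for all $x\in\operatorname{supp}w_j$. All jumps of $\pi_j$ are bounded by $C$. Finally, choose $\theta_j$ so small that adding $\theta_j\pi_j$ preserves half of the lower bounds for the first two kinds of facets. ∎

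### 4.2. Estimates for the Angle Defects

Fix $x$ and rescale lengths by $h=h(x)$. On the edges of $\mathcal T'$ in the patch, put $u_{pq}=h^{-2}\ell_{pq}^2$, and put $k=\kappa h^2$. Let $u^0_{pq}$ be the squared distance between the points with normal coordinates $\hat y_p,\hat y_q$ in the model space of curvature $k$.

In a projective chart of the model space, the geodesic simplices spanned by these points are straight, and their vertices are within $O(h^2)$ of the $y_p$. By (F), for small $\varepsilon$ they form an embedded copy of the patch. In particular, $\Theta_F(u^0,k)=0$ for every hinge $F$ containing $x$.

**Proposition 4.4.** *For small $\varepsilon$, there are continuous piecewise affine vector fields $X_j$, bounded by $C$, such that on each simplex of $\mathcal T'$ in the patch*
$$G(u,k)-G(u^0,k)=h^2\big(\sigma+O(\varepsilon)\big),\qquad \sigma=\iota\sum_{j:\,w_j(x)>0}w_j(x)\big(df_j^2-2\operatorname{sym}DX_j\big).\tag{4.3}$$
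*Moreover, $ch^2\le\iota\,\Theta_F\le Ch^2$ for every hinge $F$ containing $x$.*

*Proof.* Apply (3.3) to $M$ and to the model space, and subtract. The terms $|\hat y_p-\hat y_q|^2$ cancel. Using (2.2), (3.6), and $\hat y=y+O(h^2)$, we obtain
$$\frac{u_{pq}-u^0_{pq}}{h^2}=\iota\sum_jw_j\Big(-\tfrac13s_j^{(2)}(y_p,y_q,y_p,y_q)+\mu\big(h^{-2}b_j(p),h^{-2}b_j(q),s_j(y_p-y_q,y_p-y_q)\big)\Big)+O(h),$$
with $w_j$ and $s_j$ evaluated at $x$. Insert (4.1) and apply Lemma 2.2, which supplies the vertex values of $X_j$. The result is
$$u_{pq}-u^0_{pq}=h^2\big(\sigma(y_p-y_q,y_p-y_q)+O(\varepsilon)\big).$$

Both $u$ and $u^0$ are within $O(h^2)$ of the Euclidean squared lengths $|y_p-y_q|^2$. By (F), those lengths range over a compact family of nondegenerate simplices when $x$ ranges over a compact set. The smoothness of (3.1) now gives (4.3). In the same way, the integral formula (3.2) gives
$$\Theta_F=h^2\big(L_F(\sigma)+O(\varepsilon)\big).$$

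By Lemma 3.1,
$$\iota L_F(\sigma)=\sum_jw_j(x)\operatorname{Area}(P_j),$$
where $P_j$ is a convex polygon. Its side lengths are the jumps of $f_j$, and its exterior angles are the Euclidean dihedral angles at $F$. The sides lie between $c$ and $C$ by Proposition 4.3, and the angles lie in $[c,\pi-c]$ by (F). The polygon contains the triangle spanned by two consecutive sides, so $c\le\operatorname{Area}(P_j)\le C$. Since $\sum_jw_j>0$, the bounds on $\Theta_F$ follow for small $\varepsilon$. ∎

### 4.3. The Link Condition

In dimensions above two, negative defects do not by themselves imply an upper curvature bound. The next lemma rules out short circles in the links.

**Lemma 4.5.** *Fix a subdivision of $\mathbb R^e$, $e\ge2$, into finitely many simplicial cones. Let*
$$\sigma=-\sum_jw_j\,df_j^2+2\operatorname{sym}DX,$$
*where the sum is finite and nonempty, the $w_j$ are positive constants, $X$ and the $f_j$ are continuous and linear on each cone, and each $f_j$ has positive jumps across all facets.*

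*Let $\Psi_m$ be homeomorphisms of $\mathbb R^e$, linear on each cone, with $D\Psi_m\to I$. Let $g_m$ be Regge metrics, constant on each cone, such that*
$$g_m=\Psi_m^*\delta+\tau_m(\sigma+o(1)),\qquad \tau_m>0,\quad\tau_m\to0 .$$
*Then for large $m$, the link of the origin in $(\mathbb R^e,g_m)$ contains no isometrically embedded circle of length less than $2\pi$.*

*Proof.* Identify the link with the unit sphere $\mathbb S$ by $\Psi_m$ followed by radial projection. Write $d_m$ for the distance of the link and $d_0$ for the round distance. Then $d_m/d_0\to1$ uniformly.

*Step 1: first variation of distances.* For a Lipschitz curve $c:[0,1]\to\mathbb S$ of constant round speed $v>0$, put
$$V(c)=\frac12\int_0^1\Big(\frac{\sigma(c',c')}{v}-v\,\sigma(c,c)\Big)dt.$$
This is the first variation of its length in the link of $\delta+t\sigma$, and it is additive under concatenation.

The tensor $\sigma$ is a linear combination of products of differentials of piecewise linear functions. Each such function is built from linear functions by finitely many maxima and minima, so composition with it is continuous on $H^1(0,1)$. Suppose that curves $c_m$ of constant speeds $v_m$ converge to $c$ in $H^1$. Then $\Psi_m^{-1}c_m\to c$ in $H^1$ as well, and the length of $c_m$ in the $m$th link is
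$$v_m+\tau_mV(c)+o(\tau_m).$$

Now let $p_m\to p$ and $q_m\to q$, with $0<d_0(p,q)<\pi$, and let $[p,q]$ be the shortest round arc. We claim that
$$d_m(p_m,q_m)=d_0(p_m,q_m)+\tau_mV([p,q])+o(\tau_m).\tag{4.4}$$
The upper bound follows by using the arcs $[p_m,q_m]$. For the lower bound, parametrize $d_m$-shortest paths with constant round speeds $v_m$. Then $v_m\ge d_0(p_m,q_m)$ and $v_m\to d_0(p,q)$. The paths therefore converge uniformly and weakly in $H^1$ to $[p,q]$. Their $H^1$-norms converge too, so the convergence is strong, and the length formula applies.

*Step 2: great circles become longer.* Let $P$ be a 2-plane through the origin. The cones divide $P$ into sectors of angle less than $\pi$, and $V(P\cap\mathbb S)$ is the first variation of their total angle. Each $f_j$ is convex. Lemma 3.1, applied in $P$, gives
$$V(P\cap\mathbb S)=\sum_jw_j\operatorname{Area}\big(\operatorname{conv}\{\operatorname{proj}_P\nabla f_j|_K\}\big),$$
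where $K$ runs over the cones containing the sectors.

Suppose that one of these areas is zero. Then $f_j(v)+f_j(-v)=0$ for some nonzero $v\in P$. By convexity, $\langle\nabla f_j|_K,\pm v\rangle\le f_j(\pm v)$ for every $e$-dimensional cone $K$, so all gradients of $f_j$ have the same inner product with $v$. Since the jumps are positive, every facet normal is orthogonal to $v$. This is impossible, because the facet normals of a simplicial cone span $\mathbb R^e$. Hence $V(P\cap\mathbb S)>0$.

*Step 3: conclusion.* Suppose that along a subsequence there are isometrically embedded circles of lengths $\ell_m<2\pi$. The lengths cannot accumulate at zero, since rescaling would give an isometrically embedded circle in Euclidean space. A further subsequence therefore converges to an isometrically embedded circle in the round sphere, which must be a great circle $P\cap\mathbb S$.

Choose six equally spaced points $p^m_i$, $i\in\mathbb Z/6$, on the $m$th circle, converging to equally spaced points of $P\cap\mathbb S$. They satisfy
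$$d_m(p^m_{i-1},p^m_i)+d_m(p^m_i,p^m_{i+1})=d_m(p^m_{i-1},p^m_{i+1}).$$
By (4.4) and the additivity of $V$, the same identity holds for $d_0$ up to $o(\tau_m)$. The sides of the round hexagon with these vertices tend to $\pi/3$. By the spherical law of cosines, its turning angles are $o(\sqrt{\tau_m})$.

It follows that all six points lie within $o(\sqrt{\tau_m})$ of the great circle through $p_0^m$ and $p_1^m$. Projecting them to that circle changes their inner products, and hence the side lengths, by $o(\tau_m)$. The projected points are in cyclic order, so the round perimeter of the hexagon is $2\pi+o(\tau_m)$. Using (4.4) once more,
$$\ell_m=2\pi+\tau_mV(P\cap\mathbb S)+o(\tau_m).$$
By Step 2 this exceeds $2\pi$ for large $m$, a contradiction. ∎

### 4.4. Proof of Theorem 4.1

In the straight coordinates of any patch, $h^{-2}g=\delta+O(h^2)$ by Lemma 3.2(2), and $h^{-2}g_h=G(u,k)=\delta+O(h^2)$ by (F). Thus
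$$(1-Ch^2)g\le g_h\le(1+Ch^2)g .$$
Since $h\le\varepsilon$, this gives the required approximation for small $\varepsilon$.

If $\iota=1$, all defects are positive by Proposition 4.4, and criterion (A) gives curvature $\ge\kappa$.

Let $\iota=-1$. We claim that for each compact set $Z\subset M$ there is a number $\varepsilon_Z>0$ with the following property. If a simplex $E$ of $\mathcal T'$ has its barycenter $x$ in $Z$ and $\varepsilon(x)\le\varepsilon_Z$, then the link of $E$ contains no isometrically embedded circle of length less than $2\pi$.

If the claim fails, there is a sequence of constructions with offending simplices $E_m$, of codimension at least two, whose barycenters $x_m\in Z$ satisfy $\varepsilon_m(x_m)\to0$. By (F), after passing to a subsequence, the stars of the $E_m$ have one combinatorial type. We may also assume that the points $x_m$, the straight positions of the vertices, and the vertex values of $f_j$ and $X_j$ converge. Use the limiting straight star as a common domain, and let $E$ be the limit of $E_m$.

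Evaluate $G(u,k)$ and $G(u^0,k)$ at the barycenter of $E$ in each adjacent simplex, and pass to the quotient metrics modulo the directions of $E$. This gives two Regge metrics on a fixed subdivision of $E^\perp$ into simplicial cones. The link of the origin for the first metric is the link of $E_m$. The second metric is that of a normal space in the model geometry, so it has the form $\Psi_m^*\delta$ with $D\Psi_m\to I$.

The quotient metric depends smoothly on the metric, and its derivative at $\delta$ is restriction to $E^\perp$. By (4.3), the difference of the two quotient metrics, divided by $h_m(x_m)^2$, converges to the restriction of the limiting tensor $\sigma$ to $E^\perp$. This restriction has the form required in Lemma 4.5: one restricts $f_j$ and projects $X_j$ to $E^\perp$, subtracting their values at the barycenter. At least one limiting weight $w_j$ is positive. For each such $j$, the limiting jumps of $f_j$ are positive by Proposition 4.3. Lemma 4.5 now gives a contradiction, which proves the claim.

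Cover $M$ by a locally finite family of compact sets $Z$, and take $\varepsilon\le\varepsilon_Z$ on each of them. Criterion (B) then gives curvature $\le\kappa$.

Finally, if $M$ is compact, fix a constant $\rho$ and let the constant $\varepsilon$ tend to zero. The quantitative assertions follow from the estimate above, (F), and Proposition 4.4. ∎

## 5. Examples

**Arbitrary closed manifolds.** Since $g^{(2)}$ is an interior point of $\mathcal C_x$, a bound $|\sec|\le1$ implies $-C_n<\operatorname{cosec}<C_n$. Every closed Riemannian manifold with $|\sec|\le1$ is therefore a Lipschitz limit of piecewise hyperbolic manifolds of curvature $\ge-C_n$. It is also a Lipschitz limit of piecewise spherical manifolds of curvature $\le C_n$.

**Complex projective spaces.** Let $J$ be the complex structure of $\mathbb{CP}^m$. The average of $(\alpha\wedge J\alpha)\otimes(\alpha\wedge J\alpha)$ over unit covectors $\alpha$ is a $U(m)$-invariant Kähler curvature tensor with positive scalar curvature. It is thus a positive multiple of the Fubini–Study curvature tensor, and so $\operatorname{cosec}\ge0$. For every $\kappa<0$, Theorem 4.1 approximates $\mathbb{CP}^m$ to second order by $\kappa$-polyhedral metrics whose cone angles are all less than $2\pi$. For $m\ge2$ the first Pontryagin class is nonzero, so the tangent bundle is not stably trivial.

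**Negative curvature.** In dimension three every 2-form is decomposable, so bounds on cosectional and sectional curvature coincide. Every Riemannian 3-manifold with $\sec<\kappa$ therefore admits arbitrarily close $\kappa$-polyhedral metrics that are locally $\mathrm{CAT}(\kappa)$. In any dimension, the condition $\operatorname{cosec}<0$ is open and holds for hyperbolic space. Hence there is a constant $a(n)>0$ such that every complete manifold with $-1-a(n)\le\sec\le-1$ is a Lipschitz limit of piecewise Euclidean, locally $\mathrm{CAT}(0)$ manifolds. This extends the existence theorem of [5] to variable curvature.
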